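\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Integral Gersten injectivity fails for semistable schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
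Let $p$ be any prime, let $t$ be a uniformizer of $\Z_p$ that is transcendental over $\Q$, and let $A$ be the local ring of the surface $y^2+xy=x^3+t$ at the node of its special fibre. We show that the kernel of $K_3(A)\to K_3(\Frac A)$ surjects onto $\Q_p/\Z_p$. Gersten's conjecture, in its original integral form, is therefore false for semistable schemes in every positive residue characteristic. The classes we construct vanish on the henselization of $A$. For $p$ odd, we also prove that a regular curve with reduced special fibre, over a complete discrete valuation ring of mixed characteristic with algebraically closed residue field, satisfies the conjecture with all $p$-power coefficients exactly when it is strictly semistable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Throughout, $V$ is a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, residue field $k$ and fraction field $L_0$. A regular flat $V$-scheme of finite type is \emph{semistable} if its special fibre is a reduced divisor with normal crossings in the \'etale sense. It is \emph{strictly semistable} if, in addition, the components of that fibre are regular. For a regular local ring $A$ with fraction field $F$, Gersten's conjecture \cite{Gersten,Quillen} predicts the exactness of
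\begin{equation}\label{eq:gersten}
0\to K_m(A)\to K_m(F)\to\bigoplus_{\operatorname{ht}\mathfrak p=1}K_{m-1}(\kappa(\mathfrak p))\to\bigoplus_{\operatorname{ht}\mathfrak p=2}K_{m-2}(\kappa(\mathfrak p))\to\cdots.
\end{equation}
The version with coefficients uses the groups $K_*(-;\Z/n)$ in every term.

We show that the conjecture already fails at an ordinary double point of the special fibre.

\begin{theorem}\label{thm:main}
Let $p$ be a prime and let $t\in p\Z_p^\times$ be transcendental over $\Q$. Set
\begin{equation}\label{eq:A}
A:=\bigl(\Z_p[x,y]/(y^2+xy-x^3-t)\bigr)_{(x,y)},\qquad F:=\Frac(A).
\end{equation}
Then $A$ is a two-dimensional local ring of a semistable curve over $\Z_p$, with completion $\Z_p[[x',y']]/(x'y'-p)$, and the group
\[
\ker\bigl(K_3(A)\longrightarrow K_3(F)\times K_3(A^h)\bigr)
\]
surjects onto $\Q_p/\Z_p$. Here $A^h$ is the henselization of $A$.
\end{theorem}

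Degree three is the lowest possible for a ring of dimension two, by van der Kallen \cite{vdK}; see \cite{Li} for $K_2$ in arbitrary dimension. With finite coefficients no transcendence is needed, and the obstruction can be described completely.

\begin{theorem}\label{thm:criterion}
Assume that $p$ is odd and $k$ is algebraically closed. Let $X$ be a regular flat $V$-curve with reduced special fibre, let $A$ be its local ring at a closed point of that fibre, and put $F:=\Frac(A)$. The following are equivalent.
\begin{enumerate}
\item[(a)] The complex \eqref{eq:gersten} with $\Z/p^r$-coefficients is exact for all $m$ and $r$.
\item[(b)] The map $K_m(A;\Z/p^r)\to K_m(F;\Z/p^r)$ is injective for all $m\le2p-2$ and all $r$.
\item[(c)] The curve $X$ is strictly semistable at the given point.
\end{enumerate}
\end{theorem}

The conjecture is a theorem for rings containing a field \cite{Quillen,Panin}. For smooth $V$-schemes it reduces to the case of discrete valuation rings \cite{GilletLevine}, which is known with finite coefficients \cite{Gillet86,GeisserLevine}. Feld \cite{Feld} found that it fails with $\Z/3$-coefficients for a complete ring with cuspidal special fibre. Two preprints of OpenAI \cite{OA1,OA2} then gave two-dimensional integral counterexamples in residue characteristic $5$, in degrees five and three.

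To our knowledge the semistable case remained open. It is the first case beyond the smooth one, and it is the setting of Sato's $p$-adic \'etale Tate twists \cite{Sato}. For those twists there are positive Gersten-type results on smooth schemes \cite{Lueders} and on henselian local rings of semistable schemes \cite{Sakagaito}. Corollary~\ref{cor:sato} shows that the Zariski-local statement is false for semistable schemes. Theorem~\ref{thm:criterion} shows that, among reduced fibres, Feld's cusp illustrates the general rule.

The starting point is Feld's construction. One pushes forward a class from a divisor whose ring contains $p$-power roots of unity. The divisor is principal, but after cyclotomic base change its components have nontrivial classes in the Picard group of the generic fibre, and this is what keeps the pushforward from vanishing. On the completion of a node these Picard groups are zero. On the ring \eqref{eq:A}, the two branches lie on a single component, and the resulting loop gives a cyclic Picard group whose order is the ramification index of the base change. We therefore use the whole cyclotomic tower.

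For Theorem~\ref{thm:main} we replace the Bott element by an integral class in $K_3$, and detect its pushforward by an invariant with values in $\Q_p/\Z_p$. That this invariant is well defined follows from a weight argument over a finitely generated field. The use of a generic variety to limit the image of a $p$-adic regulator comes from Asakura and Saito \cite{AsakuraSaito}, and regulators on Tate curves were studied in \cite{Asakura}. Loops in a special fibre are also known to obstruct local-global principles \cite{CTPS}.

\section{\'Etale detection of classes supported on a divisor}

Let $n=p^r$. For a scheme $W$ of characteristic zero we use Soul\'e's Chern classes \cite{Soule}
\[
c_{i,h}\colon K_{2i-h}(W)\longrightarrow H^h(W,\mu_n^{\otimes i}).
\]
They are additive in positive degrees and compatible as $r$ varies. For $p$ odd and $2i-h\ge2$ they extend additively to $K_{2i-h}(W;\Z/n)$.

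If $\iota\colon D\to W$ is a closed point of a smooth curve, Riemann--Roch without denominators \cite[Thm.~3.1]{Gillet81} gives
\begin{equation}\label{eq:RR}
c_{i+1,h+2}\circ\iota_*=-i\cdot\iota_*\circ c_{i,h}
\end{equation}
in positive degrees. The formula holds in cohomology with supports in $D$. In particular, if $\xi\in K_4(W\setminus D)$ and $\partial_D$ denotes the residue maps, then
\begin{equation}\label{eq:residue}
\partial_Dc_{3,2}(\xi)=\pm2\,c_{2,1}(\partial_D\xi).
\end{equation}

Now let $W$ be a smooth affine curve over $\Q_p$, and put $\overline W:=W_{\Qb_p}$ and $H:=H^1(\overline W,\Z_p(1))$. Since $H^2(\overline W,\mu_n)=0$, the Hochschild--Serre spectral sequence gives a map
\[
H^2(W,\mu_n^{\otimes3})\longrightarrow H^1(\Q_p,(H/n)(2)).
\]
Composing with $c_{3,2}$ and passing to the limit, we obtain a homomorphism to continuous Galois cohomology
\[
\rho\colon K_4(W)\longrightarrow H^1(\Q_p,H(2)).
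\]
Let $H_{\mathrm u}\subset H[1/p]$ be the $\Q_p$-span of the Kummer classes of the units on $\overline W$.

\begin{lemma}\label{lem:rigid}
Let $W$ be a nonempty affine open subscheme of an elliptic curve $E/\Q_p$ whose $j$-invariant is transcendental over $\Q$. For every $\xi\in K_4(W)$, the image of $\rho(\xi)$ in $H^1(\Q_p,H[1/p](2))$ comes from $H^1(\Q_p,H_{\mathrm u}(2))$.
\end{lemma}

\begin{proof}
Choose a finitely generated subfield $M\subset\Q_p$ over which $E$, $W$ and $\xi$ are defined, and let $\overline M$ be its algebraic closure in $\Qb_p$. Put
\[
\Gamma:=\Gal(\overline M/M),\qquad \Delta:=\Gal(\overline M/M\Qb).
\]
The group $H$ does not change when $\Qb_p$ is replaced by $\overline M$. The construction of $\rho$ over $M$ therefore gives a class $\rho_M\in H^1(\Gamma,H[1/p](2))$ whose restriction to $\Q_p$ is the class under consideration.

We first show that $\rho_M|_\Delta=0$. Let $M_0$ be the number field $M\cap\Qb$. Spread $W$ and $\xi$ out to a smooth $M_0$-variety $\mathcal W$, fibred over a variety with function field $M$. The Chern class of $\xi$ in $H^2(\mathcal W_{\Qb},\Q_p(3))$ is invariant under $\Gal(\Qb/M_0)$. By \cite{Deligne}, the weights of $H^2(\mathcal W_{\Qb},\Q_p)$ are at most $4$. After twisting by $3$ they are at most $-2$, so the invariant class is zero. Its restriction to the generic fibre over $M\Qb$ determines $\rho_M|_\Delta$, which is consequently zero.

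We may thus represent $\rho_M$ by a cocycle vanishing on $\Delta$. Since $\Delta$ is normal in $\Gamma$, this cocycle takes values in $H[1/p]^\Delta(2)$. It remains to prove that $H[1/p]^\Delta\subset H_{\mathrm u}$.

Let $N/M\Qb$ be a finite extension over which the points of $E\setminus W$ are rational. Let $\mathcal D$ be the group of degree-zero divisors supported on these points. The residues give an exact sequence
\[
0\longrightarrow V_pE\longrightarrow H[1/p]\longrightarrow\mathcal D\otimes\Q_p\longrightarrow0.
\]
Up to sign, its connecting map over $N$ is the composite of the Abel--Jacobi and Kummer maps
\[
\mathcal D\otimes\Q_p\longrightarrow E(N)\otimes\Q_p\longrightarrow H^1(N,V_pE).
\]
The field $N$ is finitely generated over $\Qb$ and $j(E)\notin\Qb$. Hence $E(N)$ is finitely generated, by the Lang--N\'eron theorem \cite{LangNeron}. It follows that $H^0(N,V_pE)=0$ and that the Kummer map is injective. Therefore $H^0(N,H[1/p])$ embeds in $\ker(\mathcal D\to E(N))\otimes\Q_p$.

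The elements of this kernel are the divisors of the units on $W_N$, and the Kummer classes of those units are invariant. So $H^0(N,H[1/p])=H_{\mathrm u}$, and this space contains $H[1/p]^\Delta$.
\end{proof}

The next lemma is a form of Feld's detection of Bott--Picard products \cite[\S2]{Feld}. Feld detects his class by restricting it to a quadratic cyclotomic extension. Here the degree of the extension is divisible by $p$, and we work with coinvariants instead. The codescent argument is of the kind used by Kahn \cite{Kahn}.

\begin{lemma}\label{lem:bott}
Assume that $p$ is odd. Let $A$ be the local ring of a regular flat $V$-curve at a closed point of its special fibre, and put $F:=\Frac(A)$ and $U:=\Spec A[1/p]$. Let $n=p^r$ be such that $L:=L_0(\mu_n)$ does not contain $\mu_{pn}$, and put $G:=\Gal(L/L_0)$. Suppose that $1\le j\le p-1$ and
\begin{equation}\label{eq:coinv}
\Pic(U_L)\otimes_{\Z[G]}\mu_n^{\otimes j}\ne0 .
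\end{equation}
Then neither of the maps
\[
H^2(U,\mu_n^{\otimes(j+1)})\to H^2(F,\mu_n^{\otimes(j+1)}),\qquad K_{2j}(A;\Z/n)\to K_{2j}(F;\Z/n)
\]
is injective. If $\Pic(U_L)/p\neq0$, then \eqref{eq:coinv} holds for some $j$ in this range.
\end{lemma}

\begin{proof}
Fix a generator $\zeta$ of $\mu_n$. Let $I$ be the kernel of the surjection $\Z[G]\to\mu_n^{\otimes j}$ sending $1$ to $\zeta^{\otimes j}$. Tensoring with $\Gm$ gives an exact sequence of \'etale sheaves on $U$,
\[
0\longrightarrow\mu_n^{\otimes(j+1)}\longrightarrow I\otimes\Gm\longrightarrow\Z[G]\otimes\Gm\longrightarrow0.
\]
Comparison with the Kummer sequence of $\Z[G]\otimes\Gm$ identifies its boundary map with
\[
\delta\colon\Pic(U_L)\longrightarrow H^2(U,\mu_n^{\otimes(j+1)}),\qquad
\mathcal L\longmapsto\Cor_{L/L_0}\bigl(c_1(\mathcal L)\smile\zeta^{\otimes j}\bigr).
\]

Let $\sigma$ be a topological generator of $\Gal(L_0(\mu_{p^\infty})/L_0)$, and let $\chi$ be the cyclotomic character. Choose an integer $b\equiv\chi(\sigma)^j\pmod{pn}$. The hypothesis on $L$ says that $\chi(\sigma)^{|G|}-1$ has valuation exactly $r$. Since $p\nmid j$, the same is true of $b^{|G|}-1$. Now
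\[
\Z[G]/(\sigma-b)=\Z/(b^{|G|}-1),
\]
so multiplication by $\sigma-b$ is an injection $\Z[G]\to I$ whose cokernel has order prime to $p$. After localization at $p$, the kernel of $\delta$ is therefore $(\sigma-b)\Pic(U_L)$. In other words, $\delta$ induces an injection of the group \eqref{eq:coinv}.

Choose a closed point $P$ of $U_L$ with nonzero class in \eqref{eq:coinv}, and let $D$ be its image in $U$. Then $\delta(P)$ is nonzero and is supported on $D$. This proves the first assertion.

The ring of integers $O$ of $\kappa(P)$ is a finite $A$-algebra. Let $\beta\in K_2(O;\Z/n)$ be the Bott element of $\zeta$, and let $a\in K_{2j}(A;\Z/n)$ be the pushforward of $\beta^j$. It vanishes over $F$. Soul\'e's product formula gives $c_{j,0}(\beta^j)=\pm(j-1)!\,\zeta^{\otimes j}$. The map $c_{j,0}$ commutes with the transfer from $\kappa(P)$ to $\kappa(D)$, as one checks over an algebraic closure. Hence \eqref{eq:RR} gives
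\[
c_{j+1,2}(a|_U)=\pm j!\,\delta(P),
\]
which is nonzero because $j<p$.

Finally, every nonzero $\mathbf F_p[G]$-module has a quotient on which $G$ acts by a character with values in $\mathbf F_p^\times$. Each such character is a power of $\chi$ modulo $p$. This gives the last assertion.
\end{proof}

\section{The nodal surface and its cyclotomic base changes}

Let $t$ be any uniformizer of $\Z_p$, and let $E$ be the elliptic curve $y^2+xy=x^3+t$ over $\Q_p$. Let $v$ be the valuation of $\Qb_p$ with $v(p)=1$.

\begin{proposition}\label{prop:node}
Define $A$ by \eqref{eq:A} and put $U:=\Spec A[1/p]$.
\begin{enumerate}
\item[(i)] The ring $A$ is a local ring of a semistable $\Z_p$-curve. The maximal ideal of $A^h$ has generators $x',y'$ with $x'y'=p$.
\item[(ii)] There are $q\in\Z_p$ with $v(q)=1$ and a Galois-equivariant isomorphism $E(\Qb_p)\simeq\Qb_p^\times/q^{\Z}$. For $P\in E(\Qb_p)$, let $\nu(P)\in\Q\cap[0,1)$ be the fractional part of the valuation of a parameter of $P$. Then $P$ lies over a closed point of $U$ if and only if $\nu(P)\ne0$.
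\item[(iii)] For every nonzero rational function $f$ on $E_{\Qb_p}$, the number
\[
s(f):=\sum_P\nu(P)\ord_P(f)
\]
is an integer.
\item[(iv)] If $L/\Q_p$ is finite Galois with ramification index $e$, then $\Pic(U_L)\simeq\Z/e$, with trivial Galois action.
\end{enumerate}
\end{proposition}

\begin{proof}
The special fibre of the Weierstrass model is smooth away from the origin. Hensel's lemma gives $w$ in the maximal ideal of $A^h$ with $w^2+w=x$, and
\[
(y-xw)(y+x+xw)=y^2+xy-x^3=t.
\]
The two factors generate the maximal ideal. Dividing one of them by the unit $t/p$ proves (i).

The Weierstrass equation has $c_4=1$ and discriminant $-t(1+432t)$, and the tangents at the node are rational. So $E$ has split multiplicative reduction with $v(j(E))=-1$, and is a Tate curve with $v(q)=1$. The points with nonsingular reduction are those having a unit parameter \cite[Ch.~V, \S\S3--5]{Silverman}. The closed points of $U$ are the closed points of $E$ that specialize to the node. This proves (ii).

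Reduced modulo $\Z$, the function $\nu$ is a homomorphism $E(\Qb_p)\to\Q/\Z$. The points of a principal divisor sum to zero on $E$, which gives (iii).

For (iv), note that $\Pic(U_L)$ is the quotient of $\Pic(E_L)=\Z\oplus E(L)$ by the classes of the closed points on which $\nu$ vanishes. These classes generate $\Z\oplus O_L^\times$. The quotient is $v(L^\times)/\Z\simeq\Z/e$.
\end{proof}

At a strict crossing the situation is different.

\begin{lemma}\label{lem:strict}
Let $V\to R$ be a local map to a two-dimensional regular local ring with the same residue field. Suppose that the maximal ideal of $R$ is $(x,y)$, with $\pi=xy$ or $\pi=y$. Let $L/L_0$ be finite, and let $P\colon R\to O_L$ be a local $V$-algebra map. Then $x-P(x)$ generates the kernel of $R\otimes_VL\to L$.
\end{lemma}

\begin{proof}
By faithful flatness, we may compare the two ideals after completing the local ring $R\otimes_VO_L$ and inverting $p$. If $\pi=y$, the completion is $O_L[[x]]$ and the claim is clear. Otherwise it is $O_L[[x,y]]/(xy-\pi)$. Its quotient by $x-P(x)$ is
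\[
O_L[[y]]/\bigl(P(x)(y-P(y))\bigr),
\]
and this ring becomes $L$ after inverting $p$.
\end{proof}

Every other reduced singularity produces a Picard group that is nonzero modulo $p$.

\begin{proposition}\label{prop:picard}
Let $X$ and $A$ be as in Theorem~\ref{thm:criterion}, and suppose that $X$ is not strictly semistable at the given point. Let $m$ be the multiplicity of $A/\pi$. If $L/L_0$ is finite of degree $e\ge6m$ with $p\mid e$, then $\Pic(A\otimes_VL)/p\ne0$.
\end{proposition}

\begin{proof}
The extension is totally ramified. Let $\varpi$ be a uniformizer of $O_L$, and put $B:=A\otimes_VO_L$. The local rings $B$ and $\widehat B$ are Cohen--Macaulay, with regular generic fibre and reduced special fibre. They are therefore normal.

Let $\mathfrak p\not\ni p$ be a height-one prime of $\widehat B$. Then $\widehat B/\mathfrak p$ is finite over $O_L$, and the image of $B$ in it is a dense $O_L$-submodule, hence everything. Thus $\mathfrak p$ is extended from a prime of $B$. In particular,
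\begin{equation}\label{eq:onto}
\Pic(B[1/p])\longrightarrow\Pic(\widehat B[1/p])\quad\text{is surjective.}
\end{equation}

Suppose first that $A/\pi$ is a node. Since the crossing is not strict, $B/\varpi=A/\pi$ is a domain, so $\Pic(B[1/p])=\Cl(B)$. We have $\widehat B\simeq O_L[[x,y]]/(xy-\varpi^e)$. The class group of this singularity of type $A_{e-1}$ is $\Z/e$, generated by $(x,\varpi)$ \cite{Lipman69}. The divisor of $x-\varpi$ is the sum of $(x,\varpi)$ and the prime $(x-\varpi,y-\varpi^{e-1})$, which is extended from $B$. Hence $\Cl(B)$ surjects onto $\Z/e$, and we are done.

Suppose now that $A/\pi$ is singular and is not a node. After a choice of coordinates, Weierstrass preparation gives
\[
\widehat B=O_L[[x,y]]/(y^m+c_1y^{m-1}+\dots+c_m),\qquad c_i\in(x^i,\pi)\subset V[[x]].
\]
When $m=2$ we complete the square. As the singularity is not a node, we then have $c_1=0$ and $c_2\in(x^3,\pi)$.

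By \cite{Lipman78}, there is a resolution $Y\to\Spec\widehat B$ that is an isomorphism away from the closed point and on which the ideal $(x,\varpi^4)$ becomes invertible. Let $Y_1$ and $Y_2$ be the open sets where this ideal is generated by $x$ and by $\varpi^4$ respectively. On $Y_1\cap Y_2$ the function $x/\varpi^4$ is a unit. Since $e\geq6m$, the equation shows that $y/\varpi^4$ is integral there, hence regular. When $m=2$ the same holds for $y/\varpi^6$. In all cases
\[
y^{m-1}/(x\varpi^2)\in\Gamma(Y_1\cap Y_2,\mathcal O_Y).
\]

This \v Cech cocycle defines an element $\eta$ of the finite-length module $T:=H^1(Y,\mathcal O_Y)$. Restriction to the punctured spectrum sends $\varpi\eta$ to the class of $y^{m-1}/(x\varpi)$ in $H^2_{\mathfrak m}(\widehat B)$. That class is nonzero, because $x,\varpi$ is a regular sequence and $y^{m-1}\notin(x,\varpi)$. So $\varpi T\ne0$. Since $\varpi^2$ divides $p$, Nakayama's lemma shows that $\varpi$ does not kill $T/pT$.

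Let $Z\subset Y$ be defined by $\mathfrak m^N+(p)$, with $N$ large. It is a proper curve over $k$. The fibres of $Y$ have dimension at most one, so $H^1(Z,\mathcal O_Z)=T/pT$. As $\varpi$ kills $H^1(Z_{\mathrm{red}},\mathcal O)$, the map
\[
H^1(Z,\mathcal O_Z)\longrightarrow H^1(Z_{\mathrm{red}},\mathcal O)
\]
is not injective. The kernel of $\Pic^0_Z\to\Pic^0_{Z_{\mathrm{red}}}$ is smooth, connected and unipotent \cite[\S9.2]{BLR}, and it therefore has positive dimension. Multiplication by $p$ on $\Pic^0_Z$ then has a kernel, and hence a cokernel, of positive dimension. Since $\Pic(Z)/\Pic^0_Z(k)$ is finitely generated, $\Pic(Z)/p$ is infinite.

Line bundles on $Z$ lift to all its thickenings in $Y$, since $Z$ is a curve. They then lift to $Y$ by Grothendieck's existence theorem, so $\Pic(Y)/p$ is infinite. The map $\Pic(Y)\to\Pic(\widehat B[1/p])$ is surjective, and its kernel is generated by the finitely many components of the special fibre of $Y$. Thus $\Pic(\widehat B[1/p])/p$ is infinite, and \eqref{eq:onto} finishes the proof.
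\end{proof}

\section{Construction of the integral classes}

In this section $A$ and $F$ are as in Theorem~\ref{thm:main}, and $U:=\Spec A[1/p]$. The invariant $j(E)=-1/(t(1+432t))$ is transcendental. Let $\Lambda$ be the image of $H^1(\Q_p,\Z_p(2))$ in $H^1(\Q_p,\Q_p(2))$. By local duality and the Euler characteristic formula, the latter space is one-dimensional. Hence
\[
H^1(\Q_p,\Q_p(2))/\Lambda\simeq\Q_p/\Z_p .
\]
The function $\nu$ is Galois invariant, so $\nu(D)$ is defined for every closed point $D$ of $E$.

\begin{proposition}\label{prop:invariant}
There is a homomorphism
\[
\lambda\colon\ker\bigl(K_3(U)\to K_3(F)\bigr)\longrightarrow H^1(\Q_p,\Q_p(2))/\Lambda
\]
such that, for every closed point $\iota\colon D\to U$ and every $\alpha\in K_3(\kappa(D))$,
\begin{equation}\label{eq:lambda}
\lambda(\iota_*\alpha)=2\,\nu(D)\,\Cor_{\kappa(D)/\Q_p}c_{2,1}(\alpha).
\end{equation}
\end{proposition}

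\begin{proof}
By localization, the source of $\lambda$ is the cokernel of
\[
K_4(F)\longrightarrow\bigoplus_{D\in U}K_3(\kappa(D)).
\]
We must therefore show that, for every $\xi\in K_4(F)$,
\begin{equation}\label{eq:reciprocity}
\sum_{D}2\,\nu(D)\,\Cor_{\kappa(D)/\Q_p}c_{2,1}(\partial_D\xi)\in\Lambda.
\end{equation}
Since $\nu$ vanishes outside $U$, we may let $D$ run over all closed points of $E$.

Lift $\xi$ to $K_4(W)$ for a nonempty affine open $W\subset E$, and put $H:=H^1(\overline W,\Z_p(1))$. We compare two Galois-invariant linear forms on $H$.

The first is integral. By Proposition~\ref{prop:node}(iii), $s$ is a Galois-invariant homomorphism $\Qb_p(E)^\times\to\Z$. Restriction to the generic point and Kummer theory give
\[
s_1\colon H\longrightarrow\varprojlim_r\ \Qb_p(E)^\times/p^r\xrightarrow{\ s\ }\Z_p .
\]
The second is defined by residues:
\[
s_2:=\sum_{P\notin\overline W}\nu(P)\res_P\colon H\longrightarrow\Q_p.
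\]
On the Kummer class of a unit $f$ on $\overline W$, both forms take the value $s(f)$. So $s_1-s_2$ vanishes on $H_{\mathrm u}$, and Lemma~\ref{lem:rigid} gives
\[
(s_2)_*\rho(\xi)=(s_1)_*\rho(\xi)\quad\text{in }H^1(\Q_p,\Q_p(2)).
\]
The right side lies in $\Lambda$, because $s_1$ takes values in $\Z_p$.

To compute the left side, fix a closed point $D\in E\setminus W$. The Hochschild--Serre spectral sequence is compatible with residues. Under Shapiro's lemma, the map $H\to\bigoplus_{P\mid D}\Z_p$ therefore sends $\rho(\xi)$ to $\pm\partial_Dc_{3,2}(\xi)\in H^1(\kappa(D),\Z_p(2))$, with a universal sign. The sum map $\bigoplus_{P\mid D}\Z_p\to\Z_p$ induces corestriction. By \eqref{eq:residue}, $(s_2)_*\rho(\xi)$ is the sum in \eqref{eq:reciprocity}, up to sign.
\end{proof}

To make \eqref{eq:lambda} nonzero we need a point with $\nu(D)$ highly divisible in the denominator, together with a class whose norm is not correspondingly divisible. The cyclotomic tower provides both.

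\begin{lemma}\label{lem:norm}
Let $\gamma$ generate $\Lambda$, let $r\ge2$, and put $L:=\Q_p(\mu_{p^r})$. There is $\alpha\in K_3(O_L)$ with zero image in $K_3(\mathbf F_p)$ such that
\[
\Cor_{L/\Q_p}c_{2,1}(\alpha)\equiv2(p^2-1)\gamma\pmod{p^r\Lambda}.
\]
\end{lemma}

\begin{proof}
By local duality, the cokernel of $\Cor\colon H^1(L,\Z_p(2))\to H^1(\Q_p,\Z_p(2))$ is dual to
\[
H^1\bigl(\Gal(L/\Q_p),H^0(L,\Q_p/\Z_p(-1))\bigr).
\]
The central element $-1\in\Gal(L/\Q_p)=(\Z/p^r)^\times$ acts on the coefficients by $-1$, so this group is killed by $2$. Choose $\theta\in H^1(L,\Z_p(2))$ whose corestriction has image $2\gamma$ in $\Lambda$.

By Levine and Merkurjev--Suslin \cite{Levine,MS}, there are exact sequences
\[
K_3(L)\xrightarrow{\ c_{2,1}\ }H^1(L,\mu_{p^i}^{\otimes2})\longrightarrow K_2(L)[p^i],
\]
compatible as $i$ varies. The torsion subgroup of $K_2(L)$ is finite \cite{Merkurjev}, so its Tate module is zero. Every reduction of $\theta$ therefore comes from $K_3(L)$. Choose $\alpha_0\in K_3(L)$ with $c_{2,1}(\alpha_0)\equiv\theta$ modulo $p^r$.

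Since $K_2(\mathbf F_p)=0$, the class $\alpha_0$ lifts to $K_3(O_L)$. Since $K_3(\mathbf F_p)$ has order $p^2-1$, we may take $\alpha:=(p^2-1)\alpha_0$.
\end{proof}

Keep this notation and put $e:=[L:\Q_p]=(p-1)p^{r-1}$. Let $\zeta\in L$ be a primitive $p^r$-th root of unity, and let $P\in E(L)$ have Tate parameter $\zeta-1$. Then $\nu(P)=1/e$. The conjugates of $\zeta-1$ are distinct modulo $q^\Z$, so $P$ is a closed point of $U$ with residue field $L$. It extends to a finite morphism $\iota\colon\Spec O_L\to\Spec A$. Since $A$ is regular, we may define
\[
a_r:=\iota_*(\alpha)\in K_3(A).
\]

\begin{proposition}\label{prop:class}
The class $a_r$ vanishes in $K_3(F)$ and in $K_3(A^h)$, and
\[
\lambda(a_r|_U)=\frac{4(p+1)}{p^{r-1}}\,\gamma\pmod\Lambda .
\]
\end{proposition}

\begin{proof}
The class is supported on a divisor, so it vanishes over $F$. The displayed formula follows from \eqref{eq:lambda} and Lemma~\ref{lem:norm}, because $p^r/e\in\Z_p$.

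The ring $O_L$ is henselian, local and finite over $A$, so $A^h\otimes_AO_L=O_L$. By flat base change, $a_r|_{A^h}$ is the pushforward of $\alpha$ along $A^h\to O_L$.

Put $B:=A^h\otimes_{\Z_p}O_L$. For a finite $B$-module $\mathcal M$, the functor $-\otimes_{O_L}\mathcal M$ from finite projective $O_L$-modules to finite $A^h$-modules is exact. It sends $\alpha$ to an element $\alpha\cdot[\mathcal M]\in K_3(A^h)$. By the additivity theorem, this element is additive in short exact sequences of $B$-modules. If $\mathcal M$ is killed by $\zeta-1$, the functor factors through $\mathbf F_p$-vector spaces, and $\alpha\cdot[\mathcal M]=0$. The same therefore holds whenever $\mathcal M$ is killed by a power of $p$.

Let $h:=x'-P(x')\in B$, with $x'$ as in Proposition~\ref{prop:node}(i). It is a nonzerodivisor, so $\alpha\cdot[B/h]=0$. By Lemma~\ref{lem:strict}, the kernel of the surjection $B/h\to O_L$ is killed by a power of $p$. Hence $a_r|_{A^h}=\alpha\cdot[O_L]=0$.
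\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertions about the ring follow from Proposition~\ref{prop:node}(i). By Proposition~\ref{prop:class}, the classes $a_r$ lie in the stated kernel, and their images under $a\mapsto\lambda(a|_U)$ have unbounded order. A subgroup of $\Q_p/\Z_p$ containing elements of unbounded order is the whole group.
\end{proof}

\section{Finite coefficients and further consequences}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Clearly (a) implies (b). Suppose that (c) fails. For large $r$, the field $L=L_0(\mu_{p^r})$ does not contain $\mu_{p^{r+1}}$, and its degree is large and divisible by $p$. Proposition~\ref{prop:picard} and Lemma~\ref{lem:bott} then show that (b) fails.

Assume (c), and take all $K$-groups with $\Z/p^r$-coefficients. Choose generators $x,y$ of the maximal ideal with $\pi=xy$ or $\pi=y$, and put $U:=\Spec A[1/p]$.

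Let $D$ be a closed point of $U$ with residue field $L$, and let $P$ be the tautological $L$-point of $U_L$. The pushforward $K_m(L)\to K_m(U)$ factors through $K_m(U_L)$. By the projection formula, the map $K_m(L)\to K_m(U_L)$ is multiplication by $[\mathcal O_P]\in K_0(U_L)$. This class is zero by Lemma~\ref{lem:strict}. Localization therefore gives exact sequences
\[
0\to K_m(U)\to K_m(F)\to\bigoplus_{D\in U}K_{m-1}(\kappa(D))\to0 .
\]
It follows that \eqref{eq:gersten} has the same homology as its subcomplex
\[
0\to K_m(A)\to K_m(U)\to\bigoplus_\eta K_{m-1}(\kappa(\eta))\to K_{m-2}(k)\to0,
\]
where $\eta$ runs over the generic points of $\Spec(A/\pi)$.

By \cite{GeisserLevine}, $K_i(k)=0$ for $i>0$ and $K_i(\kappa(\eta))=0$ for $i>1$. The last map is surjective, because the components of $\Spec(A/\pi)$ are regular. Its kernel is then the $G$-theory group $G_{m-1}(A/\pi)$. In view of the localization sequence for $A$ and $U$, it suffices to show that
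\[
K_m(U)\longrightarrow G_{m-1}(A/\pi)
\]
is surjective for all $m$.

The target vanishes unless $m$ is $1$ or $2$. For $m=1$ it is generated by the boundaries of the prime factors of $\pi$. For $m=2$ it is the kernel of the sum of the valuations $\bigoplus_\eta\kappa(\eta)^\times/p^r\to\Z/p^r$. This kernel is generated by the boundaries of the symbols $\{u,z\}$, where $u\in A^\times$ and $z$ is a prime factor of $\pi$, together with the boundary of $\{x,y\}$ when $\pi=xy$. This proves (a).
\end{proof}

For the Tate curve the degree and the coefficients can be made explicit. Write $\mathfrak T_r(i)$ for Sato's $p$-adic \'etale Tate twist with $\Z/p^r$-coefficients.

\begin{corollary}\label{cor:sato}
Let $p$ be odd, and define $A$ by \eqref{eq:A} with any uniformizer $t$, for instance $t=p$. Then neither of the maps
\[
K_{2p-2}(A;\Z/p^2)\to K_{2p-2}(F;\Z/p^2),\qquad
H^2(A,\mathfrak T_2(p))\to H^2(F,\mu_{p^2}^{\otimes p})
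\]
is injective.
\end{corollary}

\begin{proof}
Take $L=\Q_p(\mu_{p^2})$ and $j=p-1$. By Proposition~\ref{prop:node}(iv), the group \eqref{eq:coinv} is $\Z/p$, so Lemma~\ref{lem:bott} applies. By the construction in \cite{Sato}, the cone of the map from $\mathfrak T_2(p)$ to the derived direct image of $\mu_{p^2}^{\otimes p}$ from the generic fibre lies in degrees at least $p$. As $p\ge3$, we have $H^2(A,\mathfrak T_2(p))=H^2(A[1/p],\mu_{p^2}^{\otimes p})$.
\end{proof}

The integral failure is not confined to dimension two or to a complete base.

\begin{corollary}
For every prime $p$, Gersten injectivity for $K_3$ fails on semistable $\Z_p$-schemes of every dimension at least two. It also fails on some semistable scheme of finite type over $\Z_{(p)}$.
\end{corollary}

\begin{proof}
Let $A$ be as in Theorem~\ref{thm:main}. Choose $0\neq a\in K_3(A)$ and $0\ne g\in A$ such that $a$ vanishes on $A[1/g]$. The ring $A$ is a retract of the local ring of $A[z_1,\dots,z_d]$ at $(x,y,z_1,\dots,z_d)$, which proves the first assertion.

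By N\'eron desingularization, $\Z_p$ is a filtered colimit of smooth $\Z_{(p)}$-algebras $R_i$. We may assume that $t/p$ and $1+432t$ are units defined in every $R_i$. The equation in \eqref{eq:A} then defines semistable $\Z_{(p)}$-schemes over the $R_i$, and $A$ is a filtered colimit of local rings $A_i$ of these schemes. For large $i$, both $a$ and $g$ come from $A_i$, and the lift of $a$ vanishes on $A_i[1/g]$. That lift is nonzero, because its image in $K_3(A)$ is nonzero.
\end{proof}

\begin{remark}
The special fibre in Theorem~\ref{thm:main} is irreducible, so the example is semistable but not strictly semistable. We do not decide the conjecture for strictly semistable schemes of higher dimension, and our results say nothing about its integral form for discrete valuation rings. We also do not know whether $K_3(A)\to K_3(F)$ is injective when $t$ is algebraic, since Lemma~\ref{lem:rigid} does not apply in that case.
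\end{remark}

\end{document}
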